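# Negative-length shortest paths in minor-free graphs in time $n(\log nL)^{o(1)}$

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix a graph $H$. Let $G$ be an $n$-vertex digraph whose underlying graph is $H$-minor-free, and let $s$ be a source. The task is to compute the distances and a shortest-path tree from $s$, or to report that a negative cycle is reachable from $s$. Integer lengths are assumed to be at least $-L$, where $L\ge2$.

**Previous results.** Yuster [Yu] obtained time $O(n^{1.392}\log L)$, and Wulff-Nilsen [WN] improved this to $\tilde O(n^{4/3}\log L)$. Both bounds were overtaken by algorithms for general graphs, such as the near-linear algorithm of Bernstein, Nanongkai and Wulff-Nilsen [BNW]. To my knowledge, the best previous bounds for $H$-minor-free graphs are these.

| Lengths | Algorithm | Time |
|---|---|---|
| integer | randomized, Li–Mowry–Rao [LMR] | $O(n\log(nL)\log n\,(\log\log n)^2)$ |
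| integer | deterministic, Duong [Du], improving Li [Li] | $O(n\log(nL)\log^2 n\log\log n)$ |
| real | randomized, Hair–Li–Li–Zhang [HLLZ] | $n^{1+o(1)}$ |
| real | deterministic, nested dissection [LRT, AST] | $O(n^{3/2})$ |

Even for planar graphs, the best bounds were $O(n\log(nL))$ [Ka] and, very recently, $O(n\log n)$ [TD].

**Theorem 1.** For every fixed $H$ and $\varepsilon>0$, the problem with integer lengths can be solved deterministically in time $O(n\log^{\varepsilon}(nL))$. For planar graphs and graphs of fixed genus, the time is $n(\log\log(nL))^{O(1)}$.

For polynomially bounded $L$, this is $o(n\log n)$, which is new even for planar graphs.

**Theorem 2.** For every fixed $H$ and $\varepsilon>0$, the problem with real lengths can be solved deterministically in time $O(n^{1+\varepsilon})$. If the decomposition in (T1) below is given, the time is $n\log^{O(1)}n$. Lengths are only added, subtracted and compared.

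The main new ingredient is Lemma 6. It extends the Monge representation of planar distances, due to Fakcharoenphol and Rao [FR], to graphs with vortices.

The second ingredient is Theorem 5, which implements Li's padded decompositions [Li] on such representations in near-linear time. Karczmarz [Ka] gave a scaling algorithm with exponent $3/2$ in this setting and asked for a near-linear one.

For general $H$, both theorems use the recent preprint [HJ] as a black box. The planar and fixed-genus results do not.

## 2. Conventions and cited results

We delete the vertices unreachable from $s$, and assume there are no loops or parallel edges. Constants may depend on $H$. Integer arithmetic is on a word RAM whose words hold the input lengths.

The size $|\Gamma|$ of a graph is its number of vertices and edges. The notation $\tilde O$ hides factors polylogarithmic in the size of the input to the lemma at hand, which may be far smaller than $n$.

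A *potential* is a function $\varphi$ with $w(uv)+\varphi(u)-\varphi(v)\ge0$ on every edge. It allows us to run Dijkstra's algorithm from arbitrary initial labels. To *solve* a digraph means to report a negative cycle, or else to compute the potential
$$\psi(v)=\text{the minimum length of a possibly empty walk ending at }v.$$
If a subroutine reports a negative cycle, the whole algorithm stops.

To avoid infinite matrix entries, we sometimes add *dummy edges* of length $\Lambda$. Here $\Lambda$ is a formal symbol larger than every real number. A length with a positive coefficient of $\Lambda$ is *huge*, and represents a missing edge or path.

A matrix is *Monge* if $M[i,j]+M[i',j']\le M[i,j']+M[i',j]$ whenever $i<i'$ and $j<j'$.

A *compressed graph* consists of vertices, *explicit edges* and *blocks*. A block is a stored Monge matrix whose rows and columns are labelled by vertices, with repetitions allowed. Each entry is an edge from its row label to its column label. The *size* of a compressed graph is its total number of vertices, explicit edges, rows and columns. Matrix entries are not counted.

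Let $\Gamma$ have no negative cycle, and let $X\subseteq V(\Gamma)$ be a set of *terminals*. An *emulator* for $(\Gamma,X)$ is a compressed graph, on a subset of $V(\Gamma)$ containing $X$, such that:

- every non-huge edge $uv$ has length at least $d_\Gamma(u,v)$;
- distances between terminals are the same as in $\Gamma$.

A potential for $\Gamma$ is also one for its emulator. If subgraphs meet only at their terminals, the union of their emulators is an emulator for their union.

We will subdivide edges, and split vertices into copies joined by zero-length edges. Walks and emulators project back to the original graph by relabelling vertices.

We use the following known results. All the algorithms are deterministic.

**(T1) Structure** (Robertson–Seymour; algorithm in [HJ, Theorem 2.1]). There is a constant $h=h(H)$ with the following property. For every $\varepsilon>0$, one can compute in time $O(m^{1+\varepsilon})$ a tree decomposition of an $H$-minor-free graph of size $m$, together with an $h$-almost embedding of each torso. Adjacent bags share at most $h$ vertices, and the output has size $O(m)$.

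The intersections of adjacent bags are the *adhesion sets*. A *torso* is the subgraph induced by a bag, with its adhesion sets made into cliques. An *$h$-almost embedding* consists of:

- at most $h$ *apices*, which are deleted;
- a base graph drawn on a surface of Euler genus at most $h$;
- at most $h$ disjoint graphs called *vortices*, which contain the remaining edges.

Each vortex meets the base in vertices $u_1,\dots,u_t$, in this order around an empty disk. These disks are disjoint. The vortex has a path decomposition into $t$ bags of size at most $h$, with $u_i$ in the $i$th bag.

For graphs of fixed genus a single bag suffices, and the embedding can be found in linear time [Mo].

**(T2) Sparsity and separators.** An $H$-minor-free graph on $n$ vertices has at most $\kappa n$ edges, where $\kappa=\kappa(H)$ (Mader). A $2/3$-balanced separator of size $O(n^{2/3})$ can be found in linear time [RW].

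**(T3) Planar distances.** A plane digraph of size $m$ can be solved in time $\tilde O(m)$ [FR]. After a further $\tilde O(m)$ time, distances between vertices of a specified face can be queried in time $O(\log m)$ [Kl].

**(T4) Planar emulators** [FR, MW]. Given a plane digraph of size $m$, a potential, and $k$ terminals on $O(1)$ faces, an emulator of size $\tilde O(k)$ can be built in time $\tilde O(m+k^2)$.

**(T5) Planar divisions** [KMS]. For $1\le\rho\le m$, a triangulated plane graph of size $m$ can be divided in linear time into $O(m/\rho)$ regions of size $O(\rho)$. Each region shares $O(\sqrt\rho)$ vertices with other regions, and these lie on $O(1)$ of its faces.

**(T6) Short cycles.** A triangulation of size $m$ of a fixed closed surface other than the sphere has a noncontractible cycle of length $O(\sqrt m)$ [AH, CHM]. A noncontractible cycle of at most twice the minimum length can be found in linear time [CCL].

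**(T7) Closest pairs** [Ep]. Let $f$ be a function of two arguments. Suppose that, for either argument, a set of candidates can be maintained under insertions, deletions and queries in time $t$ per operation. A query fixes the other argument and returns a candidate minimizing $f$. Then the minimizing pair from two dynamic sets of size at most $N$ can be maintained in amortized time $O(t\log^2N)$ per update.

## 3. Algorithms on compressed graphs

We *normalize* a compressed graph in two steps. First give each row and column a private vertex, joined to its label by a zero-length explicit edge in the appropriate direction. Then replace each original vertex by a zero-length cycle of copies, so that every vertex meets $O(1)$ explicit edges. The size grows by a constant factor.

**Lemma 3.** In a normalized compressed graph, one can maintain a set of active tails with offsets $\alpha$ and a set of active heads with offsets $\beta$. Each of the following takes amortized time $\tilde O(1)$:

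- inserting or deleting an active tail or head;
- finding the best active tail for a given head;
- finding an edge from an active tail to an active head that minimizes $\alpha(u)+w(uv)+\beta(v)$.

*Proof.* For one block, take a balanced binary tree over the rows, storing only the nodes that have active rows below them. For a node and a column $j$, consider the minimum of $\alpha(i)+M[i,j]$ over the left child, minus the minimum over the right child. By the Monge inequality, this difference is nondecreasing in $j$. Store the column where its sign changes.

A query then descends one branch of the tree. An update recomputes the stored columns along one branch, bottom-up, by binary search. The same construction works with rows and columns exchanged.

Apply (T7) to each block. Keep the block minima and the relevant explicit edges in a heap. ∎

Given a potential, Dijkstra's algorithm on the subgraph induced by a set $U$ therefore takes $\tilde O(|U|)$ time to initialize and $\tilde O(1)$ amortized time per settled vertex. Settled vertices are the active tails, and unsettled vertices are the active heads. A partial search can be undone at the same cost per vertex. Relaxing all edges inside $U$ once takes time $\tilde O(|U|)$.

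**Lemma 4 (merging).** Suppose $\Gamma$ consists of $O(1)$ vertex-disjoint solved graphs $\Gamma_i$, together with extra edges, called *links*, between their terminals. Suppose there are at most $K$ terminals and links in total, and each $\Gamma_i$ has a given emulator of size $\tilde O(K)$. Then $\Gamma$ can be solved in time $\tilde O(|\Gamma|+K^2)$.

*Proof.* Label each terminal by its value of $\psi$ in its own graph. Repeat the following $K$ times: relax all links, then run Dijkstra in every emulator from the current labels. Finally, extend the labels to all vertices by one Dijkstra computation in each $\Gamma_i$, starting nonterminals at their old values of $\psi$.

A simple path uses at most $K$ links. So if $\Gamma$ has no negative cycle, the result is $\psi$. If the result is not a potential, report a negative cycle. ∎

**Theorem 5.** In a compressed graph of size $N$ with integer lengths at least $-C$, one can report a negative cycle or compute all distances from a source in deterministic time $\tilde O(N\log(NC))$.

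*Proof.* We adapt Li's algorithm [Li], arranging that all changes other than potentials affect only explicit edges. The blocks then stay Monge.

**Scaling.** Normalize, let $N$ now denote the number of vertices, and multiply all lengths by $N+1$. Reweight by the function equal to $C(N+1)$ on row vertices and $0$ elsewhere. Block edges become nonnegative, and explicit edges have length at least $-C(N+1)$.

A phase with parameter $W$ starts with nonnegative block edges and with explicit edges of length at least $-2W$. Let $c$ be obtained by adding $W$ to every explicit edge. The phase finds a potential for $c$ and reweights by it. Block edges are then nonnegative, and explicit edges have length at least $-W$.

Run $O(\log(NC))$ phases, with $W$ descending through powers of two to $1$. At the end we have a potential for the scaled lengths with $1$ added to every explicit edge. Simple paths and cycles have at most $N$ edges. Hence the original graph has no negative cycle, and shortest paths for these lengths are shortest for the original lengths. One Dijkstra computation finishes the task.

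It remains to perform a phase in time $\tilde O(N)$. We check every claimed potential before using it, and report a negative cycle if a check fails. The time analysis is unconditional. So it suffices to prove that all checks pass when there is no negative cycle. In that case every closed walk $Q$ satisfies
$$c(Q)\ge W\cdot(\text{number of }c\text{-negative edges of }Q).\tag{1}$$

**The recursion.** Put $c^+=\max(c,0)$. A call $(U,D)$ solves the subgraph induced by $U$, with lengths $c$, under this promise:

> Every path in $U$ of nonpositive $c$-length has at most $D$ negative edges.

The first call is $(V,N)$. If $D<1$, there are no negative edges, and we return zero.

The promise passes to subsets of $U$. Moreover, suppose all $c^+$-distances between vertices of a set $U'$, measured in the whole graph, are at most $DW/2$. Then the promise holds for $(U',D/2)$, by closing a nonpositive path with a shortest return path and applying (1).

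Set
$$\eta=\frac1{10\lceil\log_2N\rceil},\qquad J=\lceil\log_{1+\eta}N\rceil+1,\qquad \Delta=\frac{DW}{4J}.$$
For $v\in R\subseteq U$, grow a $c^+$-ball around $v$ in the subgraph induced by $R$, either outward or inward. Stop at the first $i\ge0$ for which the ball of radius $(i+1)\Delta$ has at most $1+\eta$ times as many vertices as the ball of radius $i\Delta$.

Call the larger ball the *pad* and the smaller one the *core*. Since $(1+\eta)^J>N$, the pad has radius at most $J\Delta=DW/4$. It is *light* if it has at most $|U|/4$ vertices.

Start with $R=U$ and $S=\emptyset$. While $|R|>|U|/2$, choose $v\in R$ and run the outward and inward searches in lockstep. When either finds a light pad, add that pad to $S$, delete its core from $R$, and undo both searches. Charge the work to the deleted core. If neither pad is light, leave the loop. All this takes time $\tilde O(|U|)$.

Now recurse on $(S,D)$ and on the following sets, omitting empty ones.

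- If $|R|\le|U|/2$, recurse on $(R,D)$.
- Otherwise let $B^+,B^-$ be the last outward and inward pads, with cores $K^+,K^-$. Recurse on
$$(R\setminus K^+,D),\qquad (B^+\setminus K^-,D),\qquad (B^+\cap B^-,D/2).$$

The last call satisfies its promise because any two of its vertices are within distance $DW/2$ through $v$.

We have $|S|\le(1+\eta)\cdot\frac34|U|$, and a pad that is not light has a core larger than $|U|/5$. Thus every child call halves $D$ or has at most $0.9|U|$ vertices. The depth is therefore $O(\log N)$.

The child sets have total size at most $(1+\eta)|U\setminus R|+(1+2\eta)|R|\le(1+2\eta)|U|$. Hence each level of the recursion has total size $O(N)$.

**Combining the children.** We claim that a path in $U$ of $c^+$-length at most $\Delta$ splits, at single edges, into at most five subpaths that each lie in a child set.

Follow the loop, keeping a remaining subpath inside $R$. If an outward core meets it, the suffix from its first core vertex lies in the pad, and we remove that suffix. If an inward core meets it, we similarly remove the prefix through its last core vertex. At the end we have a prefix in $S$, a suffix in $S$, and a middle in $R$.

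In the second case above, we split the middle further. Before its first vertex of $K^+$, it lies in $R\setminus K^+$. The rest lies in $B^+$. That rest lies in $B^+\cap B^-$ through its last vertex of $K^-$, and in $B^+\setminus K^-$ afterwards. This proves the claim.

A path attaining $\psi(v)$ is nonpositive. By the promise, its $c^+$-length is at most $DW=4J\Delta$. It therefore splits at single edges into at most $5(4J+1)$ subpaths inside child sets.

Start with all labels zero and perform $5(4J+1)$ rounds. In each round, run Dijkstra in every child set using its potential, and then relax all edges inside $U$. This computes $\psi$. Since $J=O(\log^2N)$, it takes time $\tilde O(|U|)$. ∎

## 4. Monge matrices for a disk with a vortex

A *banded graph* $\Gamma$ has a base digraph $\Gamma_0$ drawn without crossings on a compact surface. The vertices on the boundary are called *slots*. Each slot is either *plain* or a *port*.

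Each port $x$ has a *bag* $Z_x$ of at most $h$ vertices, with $Z_x\cap V(\Gamma_0)=\{x\}$. The bags are disjoint, and the vertices of $Z_x$ have *position* $x$.

All edges outside $\Gamma_0$ are *band edges*. A band edge either lies within one bag, or runs along a boundary segment between two consecutive slots that are both ports and joins their bags.

A walk is *indexed* if we know its number of band edges and can find, in time $\tilde O(1)$, its $i$th band edge and the length of the walk before that edge.

**Lemma 6 (vortex lemma).** Let $\Gamma$ be a banded graph of size at most $m$ on a disk, with a given potential. Suppose its plain slots form $O(\log m)$ intervals. Let its $k$ terminals be the plain slots and $O(\log m)$ bag vertices. Suppose we know all distances between terminals, with an indexed shortest walk for each finite one. Then an emulator of size $\tilde O(k)$ can be built in time $\tilde O(|\Gamma|+k^2)$. The hidden factors are polylogarithmic in $m$.

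*Proof.* Write $d$ for distance in $\Gamma$ and $\delta$ for distance in $\Gamma_0$. By (T3), we can query $\delta$ between slots.

A *jump* $p\to q$ is a shortest path of $\Gamma_0$ between two slots. Two jumps *cross* if their four ends are distinct and alternate on the boundary. Crossing jumps $p\to q$ and $u\to v$ share a vertex, so they can be *uncrossed*:
$$\delta(p,v)+\delta(u,q)\le\delta(p,q)+\delta(u,v).\tag{2}$$

Join each terminal bag vertex to and from every terminal by explicit edges of the correct lengths. It remains to handle pairs of plain slots.

Cover the ordered pairs of distinct plain slots by products $A\times B$, where $A$ and $B$ are disjoint intervals of plain slots. To do so, take all pairs of maximal intervals, and recursively halve each maximal interval. This gives $\sum(|A|+|B|)=\tilde O(k)$. So it suffices to represent one product with size $\tilde O(|A|+|B|)$, in time $\tilde O((|A|+|B|)^2)$.

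**Step 1: routes and binary search.** The ports lie on the two boundary arcs between $A$ and $B$. Order each arc from $A$ towards $B$. The notation $p<q$ means that $p$ and $q$ lie on the same arc and $p$ comes first.

A *route* is a shortest walk from $a\in A$ to $b\in B$, written as a sequence $a,v_1,\dots,v_t,b$ with $t\ge1$. The $v_i$ are bag vertices. Consecutive terms are equal, or are joined by a band edge or a jump. The ports $v_1$ and $v_t$ are the *landing* and the *takeoff*.

Call $(a,b)$ *hard* if $d(a,b)<\delta(a,b)$. For each hard pair, the ends of the band edges of its indexed walk give a route. We have random access to its terms and prefix lengths.

We use two kinds of binary search on a section of $v_1,\dots,v_t$.

- **Entry search at $y$.** Suppose the first position is $\le y$ and the last is not $<y$. We find either a term in $Z_y$, or a jump $p\to q$ with $p<y$ and $q\not\le y$. Such a jump crosses every jump $a\to y$ with $a\in A$.
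- **Exit search at $x$.** Suppose the first position is not $>x$ and the last is $\ge x$. We find either a term in $Z_x$, or a jump $u\to v$ with $u\not\ge x$ and $v>x$. Such a jump crosses every jump $x\to b$ with $b\in B$.

Each search maintains two terms on opposite sides of the condition, until it meets the bag or the terms are consecutive. In the latter case their positions are not consecutive slots, so they are joined by a jump. No monotonicity of the route is needed.

**Step 2: classes.** Let $y$ be the landing of one hard route from $a$. Let $x$ be the takeoff of another, possibly the same, with target $b$. We claim that $x<y$ is impossible.

Otherwise $a\to y$ crosses $x\to b$. Since $\delta(a,y)=d(a,y)$, inequality (2) gives
$$\delta(a,b)+\delta(x,y)\le d(a,y)+\delta(x,b)\le d(a,x)+\delta(x,y)+\delta(x,b).$$
Hence $\delta(a,b)\le d(a,b)$, contradicting hardness.

Build a balanced binary tree over the ports of each arc. If the landing $y$ and takeoff $x$ of a hard route lie on the same arc, then $y\le x$. Its *class* is their lowest common ancestor, and the *interval* of that class is the set of ports below it. The remaining hard routes form two more classes, according to the arc of their takeoff.

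Each source $a$ occurs in only $O(\log m)$ classes. Indeed, let $y^*$ be its last landing on a given arc. By the claim, each of its routes that lands and takes off on that arc has $y\le y^*\le x$. Its class is thus an ancestor of $y^*$.

Say that a vertex $z$ *covers* a route with source $a$ and takeoff $x$ if
$$d(a,z)+d(z,x)=d(a,x).$$
For each class we will find $O(\log m)$ *hubs* that together cover its routes. For each route we will also find a covering hub and the two distances on the left.

For a leaf class, its port is the only hub needed. Fix any other class. Its landings lie on one arc, its takeoffs lie on one arc, and:

> (∗) For every landing $y$ and takeoff $x$ of the class, either $y<x$ or they lie on different arcs.

This property supplies the hypotheses of the searches below.

We repeatedly use the following exchange principle. If two shortest walks are replaced by two walks with the same respective ends and no larger total length, then both new walks are shortest.

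**Step 3: groups with a common prefix.** Fix a source $a$ in the class. Let $P$ be its route with the earliest takeoff $x_a$, and let $b_a$ be the target of $P$. On each route $Q$ from $a$ in the class, run an exit search at $x_a$.

If the search returns a jump $u\to v$, uncross it with $x_a\to b_a$. By the exchange principle, we may replace $Q$ by the route that follows $P$ to $x_a$, jumps to $v$, and continues along $Q$.

Every route from $a$ now has a known term in $Z_{x_a}$. Divide these routes into at most $h$ *groups* according to that term. Within each group, replace all prefixes up to that term by one of them.

Takeoffs are unchanged and no new landings appear, so (∗) still holds. Each route consists of $O(1)$ jumps and sections of original routes, so random access is retained.

The routes of a group $\mathcal G$ share a prefix, and hence a landing $y$. The prefix ends at the position of a takeoff of the class. Let $x$ be the earliest takeoff in $\mathcal G$, and put $Z(\mathcal G)=Z_y\cup Z_x$.

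Say that $\mathcal G$ *beats* $\mathcal G'$ if every route of $\mathcal G'$ is covered by a vertex of $Z(\mathcal G)$. Every group beats itself.

**Step 4: of any two groups, one beats the other.** Let $\mathcal G,\mathcal G'$ have sources $a,a'$ and landings $y,y'$, with $y'\le y$. Let $P,P'$ be their routes with the earliest takeoffs $x,x'$, and let $b,b'$ be the targets of these routes.

Run an entry search at $y$ on the common prefix of $\mathcal G'$. If it finds a term in $Z_y$, then $\mathcal G$ beats $\mathcal G'$. Otherwise every route of $\mathcal G'$ contains the same jump $p\to q$, with $p<y$, which crosses $a\to y$. Below, $\leadsto$ denotes a section of an existing route.

*Case 1: $x'\le x$.* We show that $\mathcal G'$ beats $\mathcal G$. Take $Q\in\mathcal G$, with target $c$, and run an exit search at $x'$. A term in $Z_{x'}$ covers $Q$. Otherwise we have
$$Q:\ a\to y\leadsto u\to v\leadsto c,\qquad P':\ a'\leadsto p\to q\leadsto x'\to b',$$
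where $u\to v$ crosses $x'\to b'$. Uncrossing both pairs of jumps gives
$$a\to q\leadsto x'\to v\leadsto c,\qquad a'\leadsto p\to y\leadsto u\to b'.$$
Both walks are shortest. The first keeps the takeoff of $Q$, so $x'$ covers $Q$.

*Case 2: $x<x'$.* We show that $\mathcal G$ beats $\mathcal G'$. Take $Q'\in\mathcal G'$, with target $c$. Run an exit search at $x$ on the section starting at $p$, which is allowed by $p<y$ and (∗). A term in $Z_x$ covers $Q'$. Otherwise we find a jump $u\to v$ crossing $x\to b$.

If this jump comes after $p\to q$, we have
$$P:\ a\to y\leadsto x\to b,\qquad Q':\ a'\leadsto p\to q\leadsto u\to v\leadsto c.$$
Uncrossing both pairs gives
$$a'\leadsto p\to y\leadsto x\to v\leadsto c,\qquad a\to q\leadsto u\to b.$$

If instead $u\to v$ is $p\to q$ itself, first uncross it with $a\to y$. The resulting jump $a\to v$ crosses $x\to b$, because $v>x$. Uncrossing again gives the same first walk, with $a\to b$ as the second walk.

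In both situations the first walk is shortest and keeps the takeoff of $Q'$. So $y$ covers $Q'$.

Thus one binary search selects a winner between two groups. For any route of the loser, at most one more search finds a covering vertex. The two required distances can be read from the shortest walk exhibited.

**Step 5: choosing the hubs.** Compare all pairs of groups in the class, obtaining a tournament. Some group beats at least half of the others. Select it, discard it and the groups it beats, and repeat.

The $O(\log m)$ selected groups together beat all groups. Take the vertices of their sets $Z(\mathcal G)$ as hubs, and assign each route to a hub using Step 4.

A class with $k_\gamma$ sources has at most $hk_\gamma$ groups. By Step 2, $\sum_\gamma k_\gamma=O(|A|\log m)$. So all comparisons take time $\tilde O(|A|^2)$, and all assignments take time $\tilde O(|A||B|)$.

**Step 6: the blocks.** Add dummy edges to $\Gamma_0$ in both directions between consecutive slots, and let $\hat\delta$ be the resulting distance. It satisfies (2). It equals $\delta$ where $\delta$ is finite, and is huge elsewhere.

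The matrix of $\hat\delta$ on $A\times B$, suitably ordered, is a block. It handles all pairs that are not hard.

For each class and each hub $z$ used in it, let $T$ be the set of takeoffs of the routes assigned to $z$. Create a row labelled $z$, with entries
$$M[z,b]=\min_{x\in T}\bigl(d(z,x)+\hat\delta(x,b)\bigr),\qquad b\in B.$$
For each source $a$ of those routes, add an explicit edge $az$ of length $d(a,z)$. Every non-huge entry is the length of a walk in $\Gamma$. By the definition of covering, each hard pair now has a two-edge path of the correct length.

It remains to pack the rows into few blocks. Fix an arc, and order $B$ starting from its end away from that arc. By (2), the matrix $\hat\delta(x,b)$ from the ports of that arc to $B$ is Monge. In particular, Lemma 3 computes each row in time $\tilde O(|T|+|B|)$.

Take rows $z,z'$ from classes with disjoint intervals on this arc, the interval of $z$ coming first. Let $b$ precede $b'$. Let $x$ attain $M[z,b']$ and let $x'$ attain $M[z',b]$. Then $x<x'$, so
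$$M[z,b]+M[z',b']\le d(z,x)+d(z',x')+\hat\delta(x,b)+\hat\delta(x',b')\le M[z,b']+M[z',b].$$

Hence, for each arc, tree depth and index $j$, the $j$th rows of the classes at that depth form a Monge matrix. Each row of the two remaining classes can be a block by itself.

There are $O(\log^2m)$ blocks, each with $|B|$ columns. There are $O(|A|\log^2m)$ rows and explicit edges in total. The sets $T$ have total size at most $|A||B|$. The required size and time bounds follow. ∎

## 5. Almost-embeddable graphs

**Lemma 7.** A digraph of size $m$ with a given $h$-almost embedding can be solved in time $\tilde O(m)$. If it has no negative cycle, then for any terminal set $X$ an emulator of size $\tilde O(m^{8/9}(|X|+1)^{1/9})$ can be built in time $\tilde O(m)$.

*Proof.* First remove the apices. Replace each vortex vertex by one copy in each vortex bag containing it, joining consecutive copies by zero-length edges in both directions. Put each vortex edge in one bag containing its ends. Identify the copy of $u_i$ in the $i$th bag with the base vertex $u_i$.

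Remove the interiors of the vortex disks. Make the degrees of the base bounded by replacing vertices with two-way zero-length paths. The result is a banded graph of size $O(m)$.

**Cutting.** We cut along simple curves that avoid vertices and are either closed or end on the boundary. At each crossing, a base edge $uv$ becomes a path $u,t,t',v$ with lengths $w(uv),0,0$. The vertices $t,t'$ are new plain slots on the two sides of the cut, and the edge $tt'$ is set aside as a link.

Band edges along a boundary segment containing an end of the curve also become links. The terminals of a resulting part are its plain slots and its bag vertices incident with links.

To find curves, we triangulate the current part, using a linear number of auxiliary vertices and edges. The base has bounded degree. So a path or cycle of length $\ell$ in the triangulation can be perturbed to a curve with $O(\ell+1)$ crossings.

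**Simplifying the surface.** Suppose a part has positive Euler genus. Cap each boundary circle with a cone, find a short noncontractible cycle by (T6), and cut along its portions outside the caps. This makes $O(1)$ cuts with $O(\sqrt m)$ crossings. Every resulting part has smaller Euler genus. Repeat until all parts have genus zero.

Now suppose a part has several boundary circles, and one of them, $C$, contains ports. Run breadth-first search from $C$. If another circle is within distance $\sqrt m$, cut along a shortest path to the nearest one. This reduces the number of circles.

Otherwise one of the first $\sqrt m$ levels has $O(\sqrt m)$ vertices. It separates $C$ from the other circles. Minimal separators in a triangulated sphere are cycles, so this level contains a cycle separating $C$ from some other circle. Cut along that cycle, and then along a breadth-first path from $C$ to it.

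The part containing $C$ has fewer circles than before. The other part has no more circles than before, and fewer circles with ports.

So after $O(1)$ cuts we have $O(1)$ parts and $O(\sqrt m)$ links. Each part is either a disk, or a planar graph without ports whose terminals lie on $O(1)$ faces.

**Splitting disks.** Let $\Gamma$ be a disk with $t\ge4$ ports. Divide its boundary into four arcs, each with at least $\lfloor t/4\rfloor$ ports.

Some two opposite arcs are joined by a path of length $O(\sqrt{|\Gamma|})$ in the triangulation. To find one, run breadth-first search from one arc. If the opposite arc is farther than $\sqrt{|\Gamma|}$, each of the first $\sqrt{|\Gamma|}$ levels separates the two. By the Hex lemma, each such level contains a path joining the other two arcs, and we take the smallest level.

Cut along this path and recurse. Each child has at most $6t/7$ ports, so the depth is $O(\log m)$.

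When fewer than four ports remain, turn all remaining band edges into links and declare the ports plain. This leaves one disk without ports and $O(1)$ isolated terminals.

Each cut gives a child at most one new interval of plain slots and $O(1)$ new terminal bag vertices. So every disk has the form required by Lemma 6.

A cut increases the size by a factor $1+O(|\Gamma|^{-1/2})\le1+O(t^{-1/2})$. Since $t$ decreases geometrically, the product of these factors along a branch is bounded. The disks at each depth therefore have total size $O(m)$.

Let $k(\Gamma)$ be the number of terminals of a disk. We claim that, over the whole recursion,
$$\sum_\Gamma k(\Gamma)^2=\tilde O(m).\tag{3}$$
Apart from $O(\log m)$ vertices, the terminals of a disk are slots created by the $O(\log m)$ cuts above it. By Cauchy–Schwarz, at the cost of a logarithmic factor, we may square the contribution of each cut separately.

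A cut of $\Gamma'$ creates $O(\sqrt{|\Gamma'|})$ slots. At each later depth, they are distributed disjointly among the disks. Their squared contributions at that depth thus sum to $O(|\Gamma'|)$. The initial cuts similarly contribute $O(m)$ per depth. Summing over cuts and depths proves (3).

**Processing disks bottom-up.** For each disk we compute $\psi$, all terminal distances, indexed shortest walks between terminals, and an emulator of size $\tilde O(k(\Gamma))$. For a disk without ports, use (T3) and (T4).

For any other disk, let $K$ count the terminals of its children and the links between them. Solve the disk by Lemma 4. From each of its terminals, run Dijkstra on the union of the children's emulators and the links. These searches take total time $\tilde O(K^2)$.

In each shortest-path tree, join every terminal of a child to its nearest ancestor that is also such a terminal. Each resulting edge is either a link or a shortest path in one child's emulator. In the latter case its length is the distance in that child, so we represent it by the child's indexed walk.

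Store ancestor-doubling pointers in the tree. At each node, store its distance and the number of band edges on its walk from the root. To find the $i$th band edge of a walk, locate the tree edge containing it and recurse into the child if necessary. The prefix length is accumulated on the way.

These walks have at most $m^{O(\log m)}$ band edges, so indices have $O(\log^2m)$ bits and access takes time $\tilde O(1)$. We can therefore apply Lemma 6 to build the disk's emulator. It is built afresh from the walks, so logarithmic factors in its size do not accumulate across levels.

By (3), all disks together take time $\tilde O(m)$. Process the other planar parts by (T3) and (T4). Lemma 4, with $K=O(\sqrt m)$, then solves the whole banded graph.

**Restoring apices.** Add the apices one at a time. For a new apex $z$, set
$$\psi'(z)=\min\bigl(0,\ \min_{u}(\psi(u)+w(uz))\bigr).$$
Relax the edges leaving $z$, and run Dijkstra in the old graph from the resulting labels. A simple path visits $z$ at most once. So this gives the new $\psi$ unless there is a negative cycle, which we detect by checking the result.

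**The emulator for $X$.** Put $k=|X|+1$ and $\rho=\lceil(m/k)^{2/3}\rceil$.

First consider a planar graph. Triangulate it with dummy edges and apply (T5). Keep explicitly the at most $k$ regions that contain an unshared vertex of $X$. Replace the other regions using (T4). This takes time $\tilde O(m)$ and gives size
$$\tilde O(m/\sqrt\rho+k\rho)=\tilde O(m^{2/3}k^{1/3}).\tag{4}$$

For the banded graph, represent each non-apex vertex of $X$ by one copy. Truncate the disk recursion whenever a disk has size at most $\rho$ or has no ports.

At each depth, the disks that are still cut create $\sum O(\sqrt{|\Gamma|})=O(m/\sqrt\rho)$ links. So the resulting parts have $\tilde O(m/\sqrt\rho)$ terminals in total.

Keep the links explicitly, and also the small disks that meet $X$. Replace the other small disks by their emulators. All of this has size within (4).

The remaining parts together form a planar graph. Counting the vertices of $X$, it has $k'=\tilde O(m^{2/3}k^{1/3})$ terminals. By (4), it has an emulator of size
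$$\tilde O(m^{2/3}k'^{1/3})=\tilde O(m^{8/9}k^{1/9}).$$

Finally, add explicit edges to and from each apex and each vertex of $X$, with the true distances as lengths. These take $O(1)$ Dijkstra computations and account for all paths through apices. ∎

## 6. Minor-free graphs

**Lemma 8.** Lemma 7 also holds for a digraph of size $m$ with a given decomposition as in (T1).

*Proof.* Add a vertex $o$ with a zero-length edge to every vertex, and put it in every bag as an apex. Then $\psi=d(o,\cdot)$. Root the decomposition, and assign each edge to one bag containing its ends.

For a node $t$, let $G_t$ consist of the vertices and assigned edges of its subtree. Let $J_t$ consist of the edges assigned to $t$, together with, for each child $c$, edges recording the $G_c$-distances within the adhesion set of $c$.

The graph $J_t$ is supported on the torso, so it is almost embedded. Suppose the graphs $G_c$ have no negative cycles. Then $J_t$ has a negative cycle exactly when $G_t$ does, and otherwise they have the same distances on the bag.

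Proceed bottom-up. Solve $J_t$ by Lemma 7, and compute the distances within its parent adhesion set by $O(1)$ Dijkstra computations. Then compute $d(o,\cdot)$ top-down, running Dijkstra in $J_t$ from the known labels on that adhesion set. Since $\sum_t|J_t|=O(m)$, this takes time $\tilde O(m)$.

For the emulator, put $k=|X|+1$. Mark the root and one node containing each vertex of $X$, and close the marked set under lowest common ancestors. There are $O(k)$ marked nodes.

A component of unmarked nodes is adjacent to one or two marked nodes. In the first case it is a whole subtree, and is already represented in its parent's graph $J_t$.

There are $O(k)$ components of the second kind. Represent the edges assigned to each one by the $O(1)$ distances they induce among the vertices of its two adhesion sets. This takes $O(1)$ Dijkstra computations per component.

For each marked node $t$, apply Lemma 7 to $J_t$ with these terminals:

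- the vertices of $X$ for which $t$ was chosen;
- its adhesion sets that lead towards other marked nodes.

Let $k_t$ be one plus their number, so that $\sum_t k_t=O(k)$. Every path between vertices of $X$ splits at these adhesion sets into represented subpaths. The union is therefore an emulator. By Hölder's inequality its size is
$$\tilde O\Bigl(k+\sum_t|J_t|^{8/9}k_t^{1/9}\Bigr)=\tilde O(m^{8/9}k^{1/9}).\qquad∎$$

**Proof of Theorem 2.** Apply (T1) and Lemma 8. Then run Dijkstra from $s$ using the potential found. ∎

For Theorem 1 we need a division into small pieces that can be found in linear time. We use the familiar method of contracting clusters before separating, following Frederickson [Fr].

**Lemma 9.** Let $\lambda$ be an integer with $\log n\le\lambda\le n$. In time $O(n)$ one can find a set $X\ni s$ of $O(n/\lambda)$ vertices, and divide the edges not inside $X$ into pieces, such that:

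- each piece has size $O(\lambda^9)$;
- different pieces meet only in $X$;
- $\sum_P(|V(P)\cap X|+1)=O(n/\lambda)$.

*Proof.* Work in the underlying graph. Put $s$ and all vertices of degree greater than $\lambda$ into $X$.

In each remaining component with at least $\lambda$ vertices, greedily cut a spanning tree into connected clusters with between $\lambda$ and $O(\lambda^2)$ vertices. Contracting the clusters gives an $H$-minor-free graph on at most $n/\lambda$ vertices.

Apply (T2) recursively until each component has at most $\lambda^6$ clusters. This takes time $O((n/\lambda)\log n)=O(n)$. It removes $O((n/\lambda)/(\lambda^6)^{1/3})=O(n/\lambda^3)$ clusters. Add their $O(n/\lambda)$ vertices to $X$. Each component of $G-X$ now has $O(\lambda^8)$ vertices and $O(\lambda^9)$ incident edges.

Suppose $q$ components have more than $2\kappa$ neighbours in $X$, and their neighbourhood sizes sum to $e$. Contracting them shows that $e\le\kappa(|X|+q)\le\kappa|X|+e/2$. Hence $e=O(|X|)$. Make each such component, with its incident edges, a piece.

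The other components have only $O(|X|)$ distinct neighbourhoods. To see this, process them in turn, building a minor on $X$. If a neighbourhood contains two currently nonadjacent vertices, use the component to create that edge. By sparsity this happens $O(|X|)$ times. Every other neighbourhood is a clique in the final minor. That minor has bounded degeneracy, and hence $O(|X|)$ cliques.

Radix-sort these components by neighbourhood. Greedily pack components with equal neighbourhoods into pieces with between $\lambda$ and $O(\lambda^8)$ vertices, leaving at most one smaller piece per neighbourhood. This gives $O(n/\lambda)$ pieces, each with at most $2\kappa$ vertices of $X$. ∎

**Proof of Theorem 1.** Put $\lambda=\lceil\log(nL)\rceil^{c}$ for a sufficiently large constant $c$. If $n\le\lambda$, the algorithm of Theorem 2 already meets the bounds. Otherwise apply Lemma 9.

For each piece $P$, compute the decomposition (T1). For any fixed $\varepsilon'>0$, this takes total time $O(n\lambda^{9\varepsilon'})$. For graphs of fixed genus it takes time $O(n)$.

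By Lemma 8, solve every piece and build an emulator for its vertices in $X$. The pieces have size $O(\lambda^9)$, so this takes total time $n\log^{O(1)}\lambda$.

Form the union of these emulators and the edges inside $X$. By Hölder's inequality, its size is
$$N\le n^{8/9}(n/\lambda)^{1/9}\log^{O(1)}\lambda=n\lambda^{-1/9}\log^{O(1)}\lambda.$$
Its edge lengths are at least $-nL$.

At this point no piece has a negative cycle. So the union has a negative cycle exactly when $G$ does, and otherwise it preserves all distances within $X$. Apply Theorem 5 to it. For $c$ large enough, this takes time $O(n)$.

We now know the distances from $s$ to $X$. Extend them by one Dijkstra computation in each piece, using the potential of that piece. This takes total time $O(n\log\lambda)$. A breadth-first search along the edges with $d(s,u)+w(uv)=d(s,v)$ gives a shortest-path tree.

The total time is
$$O(n\lambda^{9\varepsilon'})+n\log^{O(1)}\lambda.$$
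Taking $\varepsilon'=\varepsilon/(9c)$ gives $O(n\log^\varepsilon(nL))$. For fixed genus the first term is $O(n)$, which leaves $n(\log\log(nL))^{O(1)}$. ∎
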